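\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{{\mathcal E}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Scal}{{\rm Scal}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\inj}{{\rm inj}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Spectral gaps on loop spaces over compact manifolds\\
with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
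We prove that the Ornstein--Uhlenbeck operator of the pinned Brownian motion
measure has a spectral gap on every component of the loop space over a compact
Riemannian manifold with non-negative Ricci curvature. This includes all compact
Ricci-flat manifolds, and manifolds on which the energy has infinitely many
strict local minima. The bound is uniform in the end points and has the optimal
order for large variance. The proof shows that, without a gap, a simply connected
manifold would carry a parallel vector field.
\end{abstract}

\section{Introduction}

Consider a probability measure $d\nu^\la=Z_\la^{-1}e^{-\la E}dx$ on a Riemannian
manifold $X$, and the Dirichlet form $\E^\la(F,F)=\int|\nabla F|^2d\nu^\la$.
The spectral gap $e_2^\la$ is the largest number such that
\[
e_2^\la\,\Var_{\nu^\la}(F)\le \E^\la(F,F)\qquad\mbox{for all }F .
\]
Its size is governed by the wells of $E$. If $X$ is not compact and $E$ has local
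minima of arbitrarily high energy, the gap may vanish for every $\la$.

Loop spaces are a basic infinite dimensional instance of this situation. Let $M$
be a Riemannian manifold and let $P_{x_0,y_0}(M)$ be the space of continuous paths
$\gamma:[0,1]\to M$ from $x_0$ to $y_0$. The pinned Brownian motion measure
$\nu^\la_{x_0,y_0}$ with variance $1/\la$ plays the role of $\nu^\la$, with
$E(\gamma)=\frac12\int_0^1|\gamma'|^2dt$. The $H$-derivative defines a Dirichlet
form $\E^\la$, whose generator is the Ornstein--Uhlenbeck operator. The critical
points of $E$ are the geodesics. When $M$ is compact and simply connected, there
are geodesics of arbitrarily high energy between any two points.

If the end point is left free, the gap exists over every compact manifold, by a
theorem of Fang \cite{fang}. The pinned case is different. Gross \cite{gross}
proved a logarithmic Sobolev inequality with a potential term on loop groups, and
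observed that there is no gap when the loop space is disconnected. Over compact
simply connected manifolds, Aida \cite{aida98} proved irreducibility and a weak
form of the gap, and Gong and Ma \cite{gm} proved an inequality with a potential.
Eberle showed that the gap can vanish over a manifold diffeomorphic to a sphere
\cite{eberle1}, and that local gaps exist on sets of loops with restricted
oscillation \cite{eberle2}. Chen, Li and Wu proved the existence of the gap over
hyperbolic spaces \cite{clw1}. For compact simply connected manifolds with
$\Ric>0$ they obtained a weak Poincar\'e inequality with an explicit rate
\cite{clw2}. Aida \cite{aida15} established the gap, and found the limit of
$e_2^\la/\la$ as $\la\to\infty$, for a class of rotationally symmetric manifolds
with a pole. He pointed out there that no compact simply connected example with a
gap was known. His recent work \cite{aida25} on compact Lie groups concerns
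Dirichlet problems on domains that contain finitely many geodesics.

In this paper we prove that the gap exists over \emph{every compact simply
connected manifold with $\Ric\ge0$}. If $M$ is not simply connected, it exists on
each component of the loop space. The precise statement is
Theorem~\ref{main}. It applies, for example, to K3 surfaces and all other compact
Calabi--Yau manifolds, to compact manifolds with holonomy $G_2$ or
${\rm Spin}(7)$, and to all compact manifolds of non-negative sectional curvature.

The difficulty is that no strict positivity is assumed. Let $M$ be a convex
surface that contains a flat cylinder, and let $x_0=y_0$ lie on the cylinder. The
loop that winds $k$ times around the cylinder is a non-degenerate local minimum of
$E$, for every $k$. No instability pushes a path away from it. The path has to
diffuse sideways over a fixed distance, and we must show that this happens at a
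rate which does not tend to zero as $k\to\infty$. Eberle's counterexample is built
on a closed geodesic near which the curvature is a negative constant. Such a neck
arises from the cylinder by an arbitrarily small perturbation. So the result
cannot be obtained from a condition that is open in the metric.

Here is the idea of the proof. Suppose that $F_k$ are normalized functions whose
Dirichlet energies tend to zero. We need to show that the measures
$F_k^2d\nu^\la_{x_0,y_0}$ do not escape to infinity. When $\Ric\ge0$, the
``Laplacian of the action'' in the directions of a parallel frame is bounded above
in the mean. It follows that under these measures the path is a Brownian motion
with an almost constant drift. Thus escape is possible only along very fast
geodesics. We look at a short piece of such a geodesic and pass to the limit. A
strong maximum principle shows that the set of limiting pieces is invariant under
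parallel displacement. This forces the direction of motion to be a parallel vector
field, which cannot exist on a compact simply connected manifold.

The second order computation is a relative of the Li--Yau inequality \cite{ly}.
The parallel fields that we use appear in the differential Harnack inequalities on
path space of Haslhofer, Kopfer and Naber \cite{hkn}. We also use F\"ollmer's
description of a measure by its drift \cite{follmer} and Bony's approach to the
strong maximum principle \cite{bony}. Our estimates for short bridges follow the
Clark--Ocone--Haussmann method of \cite{gm,aida00} and Eberle's reduction to
polygons \cite{eberle2}.

In Section 2 we explain the maximum principle in $\RR^N$. Section 3 contains the
definitions and the main theorem. In Section 4 we prove the Li--Yau type
inequality and estimate the drift. In Section 5 we show that fast paths produce a
parallel vector field. Section 6 treats short bridges, and Section 7 completes
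the proof.

\section{A model in $\RR^N$ and some remarks}

The following proposition is not used later, but its proof is the model for
Section 5.

\begin{pro}\label{model}
Let $V_k\in C^\infty(\RR^N)$ satisfy $\Delta V_k\le C_0$, and let
$F_k\in C_0^\infty(\RR^N)$. Suppose that the measures $F_k^2e^{-V_k}dx$ converge
weakly to a probability measure $\sigma$, and that
$\int|\nabla F_k|^2e^{-V_k}dx\to0$. Then the support of $\sigma$ is $\RR^N$.
\end{pro}

\begin{proof}
Let $f\in C_b^\infty(\RR^N)$ and $\kappa>0$, and put $X=\nabla V_k-\kappa\nabla f$.
The integral of ${\rm div}(F_k^2e^{\kappa f-V_k}X)$ vanishes. Hence
\[
\int(|X|^2+\kappa\Delta f)F_k^2e^{\kappa f-V_k}dx
=\int\bigl(F_k^2\Delta V_k+2F_k\ip{X}{\nabla F_k}\bigr)e^{\kappa f-V_k}dx .
\]
We use $2F_k\ip{X}{\nabla F_k}\le F_k^2|X|^2+|\nabla F_k|^2$ and let $k\to\infty$.
This gives $\int\Delta f\,d\sigma_\kappa\le C_0/\kappa$, where $\sigma_\kappa$ is
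the probability measure proportional to $e^{\kappa f}\sigma$. If the support is
not $\RR^N$, some closed ball of positive radius, with center $c$, meets it in
exactly one point $z$. Take $f=e^{-\beta|x-c|^2}$ with $\beta$ so large that
$\Delta f(z)>0$. As $\kappa\to\infty$, $\sigma_\kappa$ converges to the point mass
at $z$. This is a contradiction.
\end{proof}

\begin{rem}
On the loop space there are two complications. The analogue of $\Delta V_k$ is a
double stochastic integral, and it has no pointwise upper bound. We bound its mean,
with an error that involves the Dirichlet energy. Also, the Laplacian acts in only
$n$ directions. Therefore the support is only invariant in those directions, and
the geometry of this invariance has to be analyzed.
\end{rem}

\section{Preliminaries and statement of results}

From now on $M$ is a compact connected $n$-dimensional Riemannian manifold without
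boundary. We write $d$ for the distance, $\inj$ for the injectivity radius and
$\Scal$ for the scalar curvature. Our conventions are
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Ric\,X=\sum_iR(X,e_i)e_i$.
The heat kernel of $e^{t\Delta/2}$ is $p(t,x,y)$.

It is convenient to vary the time interval instead of the variance. Let $\PP_x$ be
the law of Brownian motion starting at $x$. Let $\PP^T_{x,y}$ be the law of the
Brownian bridge from $x$ to $y$ on $[0,T]$. Let $U_t:\RR^n\to T_{\gamma_t}M$ be a
stochastic parallel frame along the path $\gamma$, and put
$b_t=\int_0^tU_s^{-1}\circ d\gamma_s$. Under $\PP_x$, $b$ is a standard Brownian
motion. A tensor read in the frame $U_t$ carries the subscript $t$, as in
$\Ric_t=U_t^{-1}\Ric\,U_t$. The natural filtration is $({\mathcal F}_t)$.

A cylindrical function is a function $F=f(\gamma_{t_1},\dots,\gamma_{t_m})$ with
$f$ smooth. For an $\RR^n$-valued path $h$ we put
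\[
\partial_hF=\sum_i\ip{\nabla_if}{U_{t_i}h(t_i)}.
\]
For an interval $I$, let $H_I$ be the space of $H^1$ paths that vanish outside the
interior of $I$, with the norm $|h|^2=\int|h'|^2dt$. Define $D_IF\in H_I$ by
$\ip{D_IF}{h}=\partial_hF$. Under $\PP^T_{x,y}$ we write $D=D_{[0,T]}$. This
operator is closable in $L^2$ (\cite{driver94,hsu97}), and $\DD$ denotes the domain
of its closure. The linear change of time identifies $\nu^\la_{x_0,y_0}$ with
$\PP^T_{x_0,y_0}$ for $T=1/\la$. Under this identification the Dirichlet form of
\cite{aida15} is
\begin{equation}\label{scaling}
\E^\la(F,F)=\la\,\EE|DF|^2,\qquad F\in\DD .
\end{equation}

Let ${\mathcal H}$ be the $\sigma$-field generated by the connected components of
$P_{x_0,y_0}(M)$, that is, by the homotopy classes with fixed end points.

\begin{thm}\label{main}
Let $M$ be compact with $\Ric\ge0$, and let $\la_0>0$. There is a constant
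$c=c(M,\la_0)>0$ such that
\begin{equation}\label{maineq}
c\la\int\bigl(F-\EE[F|{\mathcal H}]\bigr)^2d\nu^\la_{x_0,y_0}\le\E^\la(F,F)
\end{equation}
for all $0<\la\le\la_0$, all $x_0,y_0\in M$ and all $F$ in the domain of $\E^\la$.
In particular, if $M$ is simply connected, then $e_2^\la>0$ for all $\la>0$ and all
$x_0,y_0$, and $e_2^\la\ge c\la$ for $\la\le\la_0$.
\end{thm}

\begin{rem}
(1) The order $\la$ is optimal as $\la\to0$. Let $M$ be simply connected and
$T\ge2$, and take $F=f(\gamma_1)$ with $f$ non-constant. Then $|DF|$ is bounded
above and $\Var(F)$ is bounded below, uniformly in $T$. So $e_2^\la\le C\la$ for
$\la\le1/2$.

(2) We make no claim about the order as $\la\to\infty$. In that regime several
local minima of $E$ lead to exponentially small eigenvalues; see \cite{eberle2}.
The constant $c$ is obtained by compactness and is not explicit.
\end{rem}

We collect the standard facts that we use; see \cite{hsu} for background.

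Time reversal maps $\PP^T_{x,y}$ to $\PP^T_{y,x}$. It preserves $|DF|$, because it
inverts parallel translation.

Given the positions at the points of a partition of $[0,T]$, the pieces of the path
are independent bridges. Let $F\in\DD$ and let $I$ be an interval of the partition.
For almost every value of the other pieces, $F$ belongs to the Sobolev space of the
piece over $I$, and its gradient there has norm $|D_IF|$. This is clear for
cylindrical $F$ and extends by Fubini's theorem. The spaces $H_I$ are mutually
orthogonal, so $\sum_I|D_IF|^2\le|DF|^2$.

Let $\osc_I(\gamma)=\sup_{s,t\in I}d(\gamma_s,\gamma_t)$. Let $\omega_N$ be the
maximum of $\osc_I$ over the partition of $[0,T]$ into $N$ equal intervals. Then
$\omega_N\in\DD$ and $|D\omega_N|\le2\sqrt T$. This follows by approximation with
maxima over finite sets of times, as in \cite[Lemma 2.2]{aida00}.

\begin{lem}\label{heat}
The following hold for $0<t\le1$.

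$(1)$ Let $r<\inj$. On $\{d(x,y)\le r\}$, the function
$\log p(t,x,y)+\frac n2\log t+\frac{d(x,y)^2}{2t}$ and its first two derivatives in
$x$ are bounded uniformly in $t$.

$(2)$ For all $x,y$, we have $p(t,x,y)\le Ct^{-n/2}e^{-cd(x,y)^2/t}$ and
$|\nabla_x^2\log p(t,x,y)|\le Ct^{-2}$.

$(3)$ For each $r>0$ there are $\eta,c,C>0$ such that
$\PP^t_{x,y}(\osc_{[0,t]}\ge r)\le Ce^{-c/t}$ whenever $d(x,y)\le\eta$.
\end{lem}

\begin{proof}
For (1) see \cite[Theorem 1.1]{ludewig}, and for (2) see \cite{ly,hsu99}.
We prove (3). Let $\eta\le r/4$. If $\osc_{[0,t]}\ge r$, then the first half of the
path reaches distance $r/4$ from $x$, or the second half reaches distance $r/4$
from $y$. By symmetry consider the first case. Its $\PP_x$-probability is at most
$Ce^{-c_r/t}$, by the exponential martingale inequality. On ${\mathcal F}_{t/2}$
the bridge has density $p(t/2,\gamma_{t/2},y)/p(t,x,y)\le Ce^{\eta^2/2t}$ with
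respect to $\PP_x$. It remains to choose $\eta^2<c_r$.
\end{proof}

Finally we recall the integration by parts formula of Bismut and Driver
(\cite{bismut,driver92,cm}; see also \cite[Chapter 8]{hsu}). Let $h$ be adapted,
with $h(0)=0$ and $\EE\int|h'|^2dt<\infty$. Under $\PP_x$,
\begin{equation}\label{ibp}
\EE[\partial_h\Phi]=\EE[\Phi\,\delta(h)],\qquad
\delta(h)=\int\ip{h'+\tfrac12\Ric_th}{db_t},
\end{equation}
for cylindrical $\Phi$. Suppose that $h$ is deterministic and Lipschitz, and put
$\Gamma^h_t=\int_0^tR_s(\circ db_s,h(s))$. This is a skew-symmetric matrix. Then
$\partial_h$ is the derivative at $\ep=0$ under the substitution
$db\mapsto e^{-\ep\Gamma^h}db+\ep(h'+\frac12\Ric\,h)dt$, and (\ref{ibp}) comes from
Girsanov's theorem. It therefore also holds when $\Phi$ is a polynomial in smooth
functions of finitely many frames $U_t$ and in integrals such as $\delta(h)$. The
derivative is computed from
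\begin{equation}\label{rules}
\partial_h\gamma_t=U_th(t),\qquad \nabla_hU_t=U_t\Gamma^h_t,\qquad
\partial_h(db_t)=(h'+\tfrac12\Ric_th)dt-\Gamma^h_t\,db_t .
\end{equation}
Stochastic integrals without the symbol $\circ$ are It\^o integrals.

\section{A Li--Yau type inequality and the drift}

In this section $\Ric\ge0$. We call a probability measure $Q=\rho\,\PP_x$
\emph{smooth} if $\rho$ is a strictly positive cylindrical function. By Girsanov's
theorem,
\[
b_t=w_t+\int_0^tu_s\,ds,
\]
where $w$ is a $Q$-Brownian motion and the drift $u$ is bounded and adapted.
Explicitly, $U_tu_t$ is the gradient of $\log\EE[\rho|{\mathcal F}_t]$ with respect
to the current position. We put
\[
\I_I(Q)=\EE^Q|D_I\log\rho|^2,
\]
and write $\|\cdot\|$ for the norm of $L^2(Q)$. Formula (\ref{ibp}) becomes
\begin{equation}\label{ibpQ}
\EE^Q[\Phi\,\delta(h)]=\EE^Q[\partial_h\Phi+\Phi\,\partial_h\log\rho].
\end{equation}

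Let $I$ be an interval of length $3a$, where $a\le a_0$. The constants in this
section depend only on $M$ and $a_0$. Let $\psi$ be the continuous function that
vanishes outside $I$, equals $1$ on the middle third of $I$, and is linear on the
other two thirds. Let $e_1,\dots,e_n$ be the standard basis of $\RR^n$. We write
$\partial_i$ and $\Gamma^i$ for $\partial_h$ and $\Gamma^h$ with $h=\psi e_i$. Put
\[
A_t=\psi'(t){\rm Id}+\tfrac12\psi(t)\Ric_t,\qquad
\delta=\int A_t\,db_t,\qquad
W_t=\int_0^t\psi\,\Ric_s\circ db_s .
\]
The matrix $A_t$ is symmetric, and the components of $\delta$ are
$\delta_i=\delta(\psi e_i)$. Note that
\begin{equation}\label{trace}
\sum_i\Gamma^i_te_i=W_t .
\end{equation}
The sum $\sum_i\partial_i\delta_i$ is the analogue of $\Delta V_k$ in Section 2.

\begin{lem}\label{formula}
With $|A_t|$ the Hilbert--Schmidt norm,
\[
\sum_i\partial_i\delta_i=\int|A_t|^2dt+\int\ip{A_tW_t}{db_t}
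+\frac14\int\psi^2\ip{(\nabla\Scal)_t}{db_t}.
\]
\end{lem}

\begin{proof}
By (\ref{rules}),
$\partial_i\Ric_t=\psi(\nabla_{e_i}\Ric)_t+\Ric_t\Gamma^i_t-\Gamma^i_t\Ric_t$.
Since $\Gamma^i$ is skew-symmetric,
\[
\partial_i\delta_i=\int|Ae_i|^2dt+\int\ip{\Gamma^iAe_i}{db}
+\frac12\int\psi\ip{(\psi\nabla_{e_i}\Ric+\Ric\,\Gamma^i-\Gamma^i\Ric)e_i}{db}.
\]
The two terms that contain $\Gamma^i\Ric\,e_i$ cancel. The other terms with
$\Gamma^i$ add up to $\int\ip{A\Gamma^ie_i}{db}$. Now sum over $i$, and use
(\ref{trace}) and the Bianchi identity
$\sum_i(\nabla_{e_i}\Ric)e_i=\frac12\nabla\Scal$.
\end{proof}

\begin{pro}\label{liyau}
Let $Q$ be smooth. Put $\I=\I_I(Q)$ and
$\cR=\EE^Q\int\psi^2\ip{\Ric_tu_t}{u_t}dt$. Then
\begin{align}
\EE^Q\sum_i\partial_i\delta_i+\tfrac12\cR
&\le C\bigl(a^{-1}+\I+\sqrt a\,\|\delta\|\bigr),\label{key}\\
\sup_t\|W_t\|+\Bigl\|\int\psi\,\Ric_t\,db_t\Bigr\|
&\le C\sqrt a\,(1+\cR)^{1/2},\label{Wbound}\\
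\|\delta\|^2+\cR&\le C(1+\I)/a .\label{apriori}
\end{align}
\end{pro}

\begin{proof}
Converting to It\^o integrals, we have $W=B+N$, where
\[
B_t=\int_0^t\psi\bigl(\Ric_su_s+\tfrac14(\nabla\Scal)_s\bigr)ds,\qquad
N_t=\int_0^t\psi\,\Ric_s\,dw_s .
\]
Since $\Ric\ge0$, we have $|\Ric_tu_t|^2\le C\ip{\Ric_tu_t}{u_t}$. Hence
\begin{equation}\label{BN}
\EE^Q\int|B'|^2dt\le C(1+\cR),\qquad \|N_\infty\|^2\le Ca .
\end{equation}
This proves (\ref{Wbound}). By Lemma~\ref{formula},
\[
\EE^Q\sum_i\partial_i\delta_i=\EE^Q\int\Bigl(|A|^2+\ip{N}{Au}+\ip{AB}{u}
+\tfrac14\psi^2\ip{\nabla\Scal}{u}\Bigr)dt .
\]
The first term is at most $C/a$. Because $N$ is a martingale and $Au$ is adapted,
the second term is
\[
\EE^Q\Bigl\langle N_\infty,\int Au\,dt\Bigr\rangle
=\EE^Q\Bigl\langle N_\infty,\delta-\int A\,dw\Bigr\rangle
\le C\sqrt a\,\|\delta\|+C .
\]
For the last two terms we apply (\ref{ibpQ}) with $\Phi=1$ and the adapted path
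$h=\psi B\in H_I$. Here $h'+\frac12\Ric\,h=AB+\psi B'$, so
\[
\EE^Q\int\Bigl(\ip{AB}{u}+\tfrac14\psi^2\ip{\nabla\Scal}{u}\Bigr)dt
=\EE^Q[\partial_h\log\rho]-\cR .
\]
By (\ref{BN}), $\EE^Q\int|h'|^2dt\le C(1+\cR)$. Thus
$\EE^Q[\partial_h\log\rho]\le C\I^{1/2}(1+\cR)^{1/2}\le\frac12\cR+C(1+\I)$.
This proves (\ref{key}).

Finally, (\ref{ibpQ}) with $\Phi=\delta_i$ and $h=\psi e_i$ gives
\[
\|\delta\|^2=\EE^Q\sum_i\partial_i\delta_i+\EE^Q\sum_i\delta_i\,\partial_i\log\rho
\le\EE^Q\sum_i\partial_i\delta_i+\|\delta\|(2\I/a)^{1/2}.
\]
Together with (\ref{key}) this yields (\ref{apriori}).
\end{proof}

The next lemma says that the drift is almost constant, however large it may be.

\begin{lem}\label{drift}
Let $Q$ be smooth, $\I=\I_{[0,3a]}(Q)$ and $V_a=b_a/a$. Then
\begin{align}
\EE^Q\int_a^{2a}|u_t-V_a|^2dt&\le C(1+\I),\label{drift1}\\
\EE^Q\int_0^{2a}\sqrt t\,|u_t-V_a|^2dt&\le C(1+\I).\label{drift2}
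\end{align}
\end{lem}

\begin{proof}
Take $I=[0,3a]$ and put $V'=(b_{3a}-b_{2a})/a$. Then
$\delta=V_a-V'+\frac12\int\psi\,\Ric\,db$. By Proposition~\ref{liyau},
\[
\|V_a-V'\|^2+\cR\le C(1+\I)/a .
\]
Let $g=u-V_a$ on $[a,2a]$, and let $\Lambda^2$ be the left side of (\ref{drift1}).
Define an adapted path $h\in H_I$ by $h=0$ on $[0,a]$, $h(t)=\int_a^tg\,ds$ on
$[a,2a]$, and $h(t)=\psi(t)h(2a)$ on $[2a,3a]$. Then
\[
\int|h'|^2dt\le2\int_a^{2a}|g|^2dt,\qquad
|h(t)|^2\le a\,\psi(t)^2\int_a^{2a}|g|^2dt .
\]
The increment $w_{3a}-w_{2a}$ is orthogonal to $h(2a)$ in $L^2(Q)$. So
(\ref{ibpQ}) with $\Phi=1$ reads
\[
\EE^Q[\partial_h\log\rho]
=\Lambda^2+\EE^Q\ip{h(2a)}{V_a-V'}+\frac12\EE^Q\int\ip{h}{\Ric\,u}dt .
\]
Therefore
$\Lambda^2\le C\Lambda\,(\I^{1/2}+\sqrt a\,\|V_a-V'\|+a\cR^{1/2})$, which gives
(\ref{drift1}).

Let $a_j=2^{-j}a$. We apply (\ref{drift1}) with $a_j$ in place of $a$. Since
\[
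V_{2a_j}-V_{a_j}=\frac1{2a_j}\Bigl(w_{2a_j}-w_{a_j}
+\int_{a_j}^{2a_j}(u_t-V_{a_j})dt\Bigr),
\]
summation gives $\|V_{a_j}-V_a\|^2\le C(1+\I)/a_j$. Hence
$\EE^Q\int_{a_j}^{2a_j}|u_t-V_a|^2dt\le C(1+\I)$ for all $j\ge0$. Multiply by
$\sqrt{2a_j}$ and sum over $j$ to obtain (\ref{drift2}).
\end{proof}

\section{Fast paths and parallel vector fields}

The aim of this section is to exclude large constant drifts.

\begin{pro}\label{nofast}
Suppose that $M$ is simply connected and $\Ric\ge0$. Let $\ell>0$. There do not
exist smooth measures $Q_k=\rho_k\PP_{x_k}$, with drifts $u^k$, and non-random
vectors $V_k\in\RR^n$, such that
\begin{equation}\label{fast}
|V_k|\to\infty,\qquad \I_{[0,\ell]}(Q_k)\to0,\qquad
\sup_k\EE^{Q_k}\int_0^\ell|u^k_t-V_k|^2dt<\infty .
\end{equation}
\end{pro}

Let $SM$ be the unit tangent bundle. For $0<r<\inj/2$, put
\[
\Sigma_r=\{(x,\exp_x(rv),\exp_x(2rv))\mid v\in SM,\ x\mbox{ the base point of }v\}
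\subset M^3 .
\]
We identify $\Sigma_r$ with $SM$. For $z=(z_0,z_1,z_2)$ near $\Sigma_r$, let $P_j$
be the parallel translation along the minimal geodesic from $z_0$ to $z_j$. For
$e\in T_{z_0}M$ put $e^\sharp=(e,P_1e,P_2e)\in T_zM^3$. A vector field $X$ on $M$
thus defines a smooth vector field $X^\sharp$ near $\Sigma_r$.

\begin{lem}\label{invariant}
Suppose that $\Ric\ge0$ and that $(\ref{fast})$ holds. For each $0<r<\inj/2$ there
is a non-empty compact set $S_r\subset\Sigma_r$ which is invariant under the flow
of $X^\sharp$ for every smooth vector field $X$ on $M$.
\end{lem}

\begin{proof}
\emph{Step 1: the limit measure.} Put $\tau_k=r/|V_k|$ and $t_j=\ell/2+j\tau_k$ for
$j=0,1,2$. Let $z=(\gamma_{t_0},\gamma_{t_1},\gamma_{t_2})$. On $[t_0,t_2]$, the
path $b$ is the sum of three terms. The first is a linear motion of length $2r$.
The second is a Brownian motion run for the time $2\tau_k\to0$. The third has total
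variation at most $(2\tau_k\int_0^\ell|u^k-V_k|^2dt)^{1/2}$, which tends to $0$ in
probability.

We apply Gronwall's inequality to the equation for $U$ on the compact frame bundle.
It shows that, on $[t_0,t_2]$, $U$ is a parallel frame along a geodesic of length
$2r$, up to an error which tends to $0$ in probability. Hence, along a subsequence,
the law of $z$ under $Q_k$ converges to a probability measure $\sigma$ on
$\Sigma_r$, and
\begin{equation}\label{transport}
U_{t_j}-P_jU_{t_0}\to0\quad\mbox{in probability},\qquad j=1,2 .
\end{equation}
Let $S_r$ be the support of $\sigma$.

\emph{Step 2: an inequality for $\sigma$.} Let $f\in C^\infty(M^3)$. Near
$\Sigma_r$ define $\xi(z)\in T_{z_0}M$ and $Lf(z)$ by
\[
\ip{\xi}{e}=df(e^\sharp),\qquad Lf=\sum_i\ip{\nabla_{\epsilon_i^\sharp}\xi}{\epsilon_i},
\]
where $(\epsilon_i)$ is an orthonormal basis of $T_{z_0}M$. We extend $\xi$ and
$Lf$ smoothly to $M^3$ by a cut-off function, so that $|\xi|\le C|\nabla f|$. Let
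$\sigma_\kappa$ be the probability measure proportional to $e^{\kappa f}\sigma$. We
claim that, for all large $\kappa$,
\begin{equation}\label{carleman}
\int Lf\,d\sigma_\kappa\le C\Bigl(1+\int|\nabla f|^2d\sigma_\kappa\Bigr),
\end{equation}
where $C$ does not depend on $f$ or $\kappa$.

Fix $\kappa\ge\max(1,3/\ell)$. Let $\tilde Q_k$ be the smooth measure whose density
$\tilde\rho_k$ is proportional to $e^{\kappa f(z)}\rho_k$. We use the notation of
Section 4 for $\tilde Q_k$, with $a=1/\kappa$ and with $I$ centered at $\ell/2$.
Expectations and norms now refer to $\tilde Q_k$, and $o(1)$ refers to
$k\to\infty$. For large $k$ we have $\psi(t_j)=1$ for $j=0,1,2$. The density of
$\tilde Q_k$ with respect to $Q_k$ is bounded uniformly in $k$. So
(\ref{transport}) remains valid and $\|D_I\log\rho_k\|=o(1)$. Since
$\sup_t|h(t)|\le\sqrt{3a}\,|h|$ for $h\in H_I$, we obtain
\begin{equation}\label{Itilt}
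\I_I(\tilde Q_k)\le C\kappa^2a\,\|\nabla f(z)\|^2+o(1)
=C\kappa\|\nabla f(z)\|^2+o(1).
\end{equation}
Put $\xi_i=\ip{\xi(z)}{U_{t_0}e_i}$. By (\ref{rules}), (\ref{trace}) and
(\ref{transport}),
\[
\partial_i\log\tilde\rho_k=\kappa\xi_i+o(1),\qquad
\sum_i\partial_i\xi_i=Lf(z)+\ip{\xi(z)}{U_{t_0}W_{t_0}}+o(1),
\]
with errors in $L^2(\tilde Q_k)$. Let $Y_i=\delta_i-\kappa\xi_i$. We apply
(\ref{ibpQ}) with $\Phi=Y_i$ and $h=\psi e_i$, and sum over $i$. This gives
\[
\|Y\|^2+\kappa\,\EE[Lf(z)]
=\EE\sum_i\partial_i\delta_i-\kappa\,\EE\ip{\xi(z)}{U_{t_0}W_{t_0}}
+o(1)(1+\|Y\|).
\]
By (\ref{key}) and (\ref{Itilt}), the first term on the right is at most
\[
-\tfrac12\cR+C\kappa\bigl(1+\|\nabla f(z)\|^2\bigr)
+C\kappa^{-1/2}\bigl(\|Y\|+\kappa\|\xi(z)\|\bigr)+o(1).
\]
By (\ref{Wbound}), the second term is at most
\[
C\sqrt\kappa\,\|\xi(z)\|(1+\cR)^{1/2}\le\tfrac12(1+\cR)+C\kappa\|\xi(z)\|^2 .
\]
The terms with $\cR$ cancel, and the terms linear in $\|Y\|$ are absorbed by
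$\|Y\|^2$. Thus
\[
\kappa\,\EE[Lf(z)]\le C\kappa\bigl(1+\|\nabla f(z)\|^2\bigr)+o(1).
\]
The law of $z$ under $\tilde Q_k$ converges to $\sigma_\kappa$, so
(\ref{carleman}) follows.

\emph{Step 3: the maximum principle.} Suppose that the restriction of $f$ to $S_r$
attains its maximum at a single point $z^*$. As $\kappa\to\infty$, $\sigma_\kappa$
converges to the point mass at $z^*$. Hence
\[
Lf(z^*)\le C\bigl(1+|\nabla f(z^*)|^2\bigr).
\]
Apply this to $\beta^{-1}e^{\beta(f-f(z^*))}$ with $\beta>0$. The gradient at $z^*$
is unchanged, while the left side becomes $Lf(z^*)+\beta|\xi(z^*)|^2$. Since
$\beta$ is arbitrary, $\xi(z^*)=0$. That is, $X^\sharp f(z^*)=0$ for every $X$.

In a chart, let a closed ball with center $c$ meet $S_r$ only at a boundary point
$z^*$. Choose $f=-|\cdot-c|^2$ near the ball, with $f<f(z^*)$ outside the ball. We
find that $X^\sharp(z^*)$ is orthogonal to $z^*-c$. Bony's theorem
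\cite[Th\'eor\`eme 2.1]{bony} states that a closed set is invariant under the flow
of a Lipschitz vector field which is orthogonal to all such exterior normals. This
completes the proof.
\end{proof}

\begin{lem}\label{holonomy}
Let $M$ be simply connected and $v_*\in SM$. Suppose that $R(\cdot,v)v=0$ for every
parallel translate $v$ of $v_*$ along a piecewise smooth curve. Then $v_*$ extends
to a parallel vector field.
\end{lem}

\begin{proof}
Let $v\in T_xM$ be such a translate, and let ${\mathfrak h}$ be the holonomy algebra
at $x$. Put $\Theta(e,f,g)=\ip{R(v,e)f}{g}$ for $e,f,g\in T_xM$. We show that
$\Theta=0$. Since $\Theta(e,f,g)=\ip{R(f,g)v}{e}$ and $R(f,g)\in{\mathfrak h}$,
\begin{equation}\label{normal}
\Theta(e,\cdot,\cdot)=0\qquad\mbox{if }e\perp{\mathfrak h}v .
\end{equation}
Let $w\in{\mathfrak h}v$. We differentiate $\ip{R(e,v)v}{f}=0$ along the holonomy
orbit in the direction $w$. This gives $\ip{R(e,w)v}{f}+\ip{R(e,v)w}{f}=0$, that is,
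\begin{equation}\label{sym}
\Theta(f,w,e)=\Theta(e,f,w)\qquad\mbox{for all }e,f .
\end{equation}
The Bianchi identity $\Theta(w,e,f)+\Theta(e,f,w)+\Theta(f,w,e)=0$ now yields
\begin{equation}\label{bianchi}
\Theta(w,e,f)=-2\,\Theta(e,f,w).
\end{equation}
If $e\perp{\mathfrak h}v$, the right side vanishes by (\ref{normal}). If
$e\in{\mathfrak h}v$, we use (\ref{bianchi}) with $e$ in the first place, and then
(\ref{sym}):
\[
\Theta(e,f,w)=-2\,\Theta(f,w,e)=-2\,\Theta(e,f,w).
\]
So the right side of (\ref{bianchi}) vanishes again. With (\ref{normal}), this
proves $\Theta=0$.

Thus $R(f,g)v=0$ for all translates $v$ of $v_*$. By the Ambrose--Singer theorem,
the holonomy algebra annihilates $v_*$. The holonomy group is connected because $M$
is simply connected, so it fixes $v_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nofast}]
Suppose that (\ref{fast}) holds. Let $r$ be small, and regard the set $S_r$ of
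Lemma~\ref{invariant} as a subset of $SM$. A flow line of $X^\sharp$ in $S_r$ is a
curve $v(\theta)$ in $SM$ lying over an integral curve of $X$. The geodesics
$s\mapsto\exp(sv(\theta))$, $0\le s\le2r$, give a Jacobi field $J$ with
$J'(0)=\nabla_\theta v$. By the definition of $X^\sharp$, in a parallel frame along
the geodesic,
\[
J(0)=J(r)=J(2r)=e,
\]
where $e$ is the value of $X$ at the base point.

The Jacobi equation and $J(0)=J(2r)=e$ give $\sup|J-e|\le Cr^2\sup|J|$. So, for
small $r$, we have $|J-e|\le Cr^2|e|$ and $|J''|\le C|e|$. Since $J'$ has mean zero,
$|J'|\le Cr|e|$. Moreover $J''=-R(e,v)v+O(r)|e|$, and the second difference
$J(0)-2J(r)+J(2r)$ vanishes. We conclude that
\begin{equation}\label{almost}
|\nabla_\theta v|\le Cr|X|,\qquad\quad
|R(e,v)v|\le Cr|e|\quad\mbox{for all $v\in S_r$ and all $e$}.
\end{equation}

Choose $v_r\in S_r$ with $v_r\to v_*$ along a sequence $r\to0$. A broken geodesic
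that starts at the base point of $v_*$ is a finite concatenation of integral curves
of smooth vector fields. Follow the corresponding flows in $S_r$, starting from
$v_r$. By the first estimate in (\ref{almost}), the end points converge to the
parallel translate $v$ of $v_*$. By the second estimate, $R(\cdot,v)v=0$. By
approximation the same holds for translates along all piecewise smooth curves.

Lemma~\ref{holonomy} gives a parallel unit vector field on $M$. Since $M$ is simply
connected, this field is the gradient of a function. That function has no critical
point, which is impossible on a compact manifold.
\end{proof}

\section{Estimates for short bridges}

No curvature assumption is needed in this section. Fix $0<r_0<\inj/2$ such that
$\|\nabla^2_x(d(x,y)^2/2)-{\rm Id}\|\le1/4$ whenever $d(x,y)\le r_0$.

We work under $\PP^\tau_{x,y}$ with $\tau\le1$. In this section
\[
w_t=b_t-\int_0^tU_s^{-1}\nabla\log p(\tau-s,\gamma_s,y)\,ds,
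\]
which is a Brownian motion. Put
\[
K_t=U_t^{-1}\nabla^2\log p(\tau-t,\gamma_t,y)\,U_t-\tfrac12\Ric_t .
\]
Let $\tilde K_t=K_t$ if $d(\gamma_t,y)\le r_0$, and
$\tilde K_t=-(\tau-t)^{-1}{\rm Id}$ otherwise. By Lemma~\ref{heat}\,(1),
\begin{equation}\label{Ktilde}
\tilde K_t\le-\frac{3}{4(\tau-t)}+C,\qquad\|\tilde K_t\|\le\frac{C}{\tau-t}.
\end{equation}
Let $v\in\RR^n$, and let $g$ be an adapted process with $\int_0^\tau|g|^2dt$
bounded. Define $h$ and $Z$ by
\[
h'=\tilde Kh+g,\quad h(0)=v,\qquad Z=\int_0^\tau\ip{(\tilde K_t-K_t)h(t)}{dw_t}.
\]

\begin{lem}\label{coh}
$(1)$ We have $h(\tau)=0$ and
$\int_0^\tau|h'|^2dt\le C\bigl(|v|^2/\tau+\int_0^\tau|g|^2dt\bigr)$.

$(2)$ $Z$ is bounded in $L^2$, uniformly in $x,y$ for fixed $\tau$ and fixed bounds
on $v$ and $g$. It vanishes almost surely on $\{\osc_{[0,\tau]}\le r_0\}$.

$(3)$ Let $G$ be a cylindrical function with times in $(0,\tau)$. Then
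$G=\EE G+\int\ip{H_t}{dw_t}$ for an adapted process $H$, and
\begin{equation}\label{star}
\EE[\partial_hG]=\ip{\nabla_x\EE^\tau_{x,y}[G]}{U_0v}
+\EE\int_0^\tau\ip{H_t}{g_t}dt+\EE[GZ].
\end{equation}
\end{lem}

\begin{proof}
(1) By (\ref{Ktilde}),
\[
|h(t)|\le C\Bigl(\frac{\tau-t}{\tau}\Bigr)^{3/4}|v|
+C\int_0^t\Bigl(\frac{\tau-t}{\tau-s}\Bigr)^{3/4}|g_s|\,ds .
\]
Hence $h$ is bounded and $h(\tau)=0$. By Hardy's inequality, the operator
$g\mapsto\theta^{-1/4}\int_\theta^\infty s^{-3/4}g(s)ds$ is bounded on
$L^2((0,\infty),d\theta)$. This bounds the $L^2$ norm of $h/(\tau-t)$, and so that
of $h'$.

(2) By Lemma~\ref{heat}\,(2),
$\|\tilde K_t-K_t\|\le C(\tau-t)^{-2}1_{\{d(\gamma_t,y)>r_0\}}$. For $t\ge\tau/2$,
the event in this bound has probability at most $C_\tau e^{-c/(\tau-t)}$. This gives
the $L^2$ bound. On $\{\osc_{[0,\tau]}\le r_0\}$ the integrand of $Z$ is identically
zero, so $Z=0$ there by the local property of the It\^o integral.

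(3) Let $G=f(\gamma_{t_1},\dots,\gamma_{t_m})$. Between consecutive times $t_i$ we
have $\EE[G|{\mathcal F}_t]=\phi(t,\gamma_t)$. Here $\phi$ is smooth, depends on the
earlier $\gamma_{t_j}$ as parameters, and satisfies
\[
\partial_t\phi+\tfrac12\Delta\phi+\ip{\nabla\log p(\tau-t,\cdot,y)}{\nabla\phi}=0 .
\]
Thus $H_t=U_t^{-1}\nabla\phi(t,\gamma_t)$. We differentiate the equation and use
Bochner's formula. This shows that $dH_t+K_tH_t\,dt$ is a martingale differential
between the times $t_i$. At these times the chain rule gives
\[
H_{t_i-}-H_{t_i+}=U_{t_i}^{-1}\EE[\nabla_if|{\mathcal F}_{t_i}].
\]
Also $U_0H_0=\nabla_x\EE^\tau_{x,y}[G]$, and $H=0$ after $t_m$. It\^o's formula for
$\ip{H_t}{h(t)}$ on $[0,t_m]$, where all coefficients are bounded, yields
\[
\EE[\partial_hG]=\ip{H_0}{v}+\EE\int\ip{H_t}{h'-K_th}dt .
\]
Since $h'-Kh=g+(\tilde K-K)h$, this is (\ref{star}).
\end{proof}

Now consider $\PP^T_{x,y}$ with $T=N\tau$ and $\tau\le1$. Let
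${\bf x}=(x_1,\dots,x_{N-1})\in M^{N-1}$, with $x_i=\gamma_{i\tau}$, be the polygon
of the path. Its law has a smooth positive density.

\begin{lem}\label{polygon}
Let $G\in\DD$ vanish almost surely outside $\{\omega_N\le r_0\}$, and put
$\bar G({\bf x})=\EE[G|{\bf x}]$. Then $\bar G\in W^{1,2}(M^{N-1})$ and
\begin{align}
\EE(G-\bar G)^2&\le C\,\EE|DG|^2,\label{localP}\\
\sqrt\tau\,|\nabla_{x_i}\bar G|&\le C\,\EE\bigl[|DG|\,\big|\,{\bf x}\bigr]
\quad\mbox{a.e.},\label{gradient}
\end{align}
where $C$ depends only on $M$.
\end{lem}

\begin{proof}
First let $N=1$. For $v=0$, the representation of $G$ and the identity (\ref{star})
extend by continuity to all $G\in\DD$, with $\partial_hG=\ip{DG}{h}$. For our $G$ we
have $GZ=0$. Take $g=H$ up to the time when $\int|H|^2dt$ reaches $m$, and $g=0$
afterwards. Then
\[
\EE\int|g|^2dt=\EE\ip{DG}{h}\le C\bigl(\EE|DG|^2\bigr)^{1/2}
\Bigl(\EE\int|g|^2dt\Bigr)^{1/2}.
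\]
Letting $m\to\infty$ gives $\Var(G)\le C\,\EE|DG|^2$. For general $N$, the pieces are
independent given ${\bf x}$. So (\ref{localP}) follows by tensorization, together
with $\sum_I|D_IG|^2\le|DG|^2$.

To prove (\ref{gradient}), let $X$ be a smooth vector field on $M$. On the piece
after $i\tau$, take the field $U_th(t)$ of Lemma~\ref{coh} with $g=0$ and initial
value $X(x_i)$. On the piece before $i\tau$, do the same for the reversed bridge.
Extend by zero elsewhere. In the frame $U$ this is a random element $h$ of
$H_{[0,T]}$ with $|h|\le C|X(x_i)|/\sqrt\tau$. Let $Z^+$ and $Z^-$ be the stochastic
integrals that belong to the two pieces.

Suppose first that $G$ is any cylindrical function. Then $\bar G$ depends on $x_i$
directly and through the laws of the two pieces. Applying (\ref{star}) to each
piece, we get
\[
\ip{\nabla_{x_i}\bar G}{X(x_i)}
=\EE\bigl[\ip{DG}{h}-G(Z^++Z^-)\,\big|\,{\bf x}\bigr].
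\]
By Lemma~\ref{coh}\,(1) and (2), the right side is a continuous map from $\DD$ to
$L^2(M^{N-1})$. So the identity holds in the weak sense for all $G\in\DD$. For the
function $G$ of the lemma, $G(Z^++Z^-)=0$. This proves (\ref{gradient}).
\end{proof}

\section{Proof of Theorem~\ref{main}}

In the next two results, $M$ is simply connected and $\Ric\ge0$. We consider
sequences $(x_k,y_k,T_k)\to(x,y,T)$ with $0<T<\infty$, and we write $\EE_k$ for the
expectation under $\PP^{T_k}_{x_k,y_k}$. The number $N$ runs through the powers
of $2$.

\begin{lem}\label{tight}
Let $F_k$ be cylindrical functions with $\EE_kF_k^2=1$ and $\EE_k|DF_k|^2\to0$.
Then for every $r>0$,
\[
\lim_{N\to\infty}\limsup_{k\to\infty}\EE_k\bigl[F_k^2\,;\,\omega_N\ge r\bigr]=0 .
\]
\end{lem}

\begin{proof}
By time reversal, it suffices to treat the oscillations in $[0,T_k/2]$. Put
$a=T_k/4$. Choose $t'\in(3a,T_k)$ beyond all the times on which $F_k$ depends, and
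let
\[
\rho_k=\frac{F_k^2+1}{2}\cdot\frac{p(T_k-t',\gamma_{t'},y_k)}{p(T_k,x_k,y_k)},
\qquad Q_k=\rho_k\PP_{x_k}.
\]
Then $Q_k$ is smooth, and it agrees with $\frac12(F_k^2+1)\PP^{T_k}_{x_k,y_k}$ on
${\mathcal F}_{t'}$. Moreover $\I_{[0,3a]}(Q_k)\le2\,\EE_k|DF_k|^2\to0$.

We claim that $V=b_a/a$ is tight under the measures $Q_k$. If not, then along a
subsequence $Q_k(|V|\ge L_k)\ge q>0$ with $L_k\to\infty$. Consider the random
variables
\[
\EE^{Q_k}\bigl[|D_{[a,2a]}\log\rho_k|^2\,\big|\,{\mathcal F}_a\bigr],\qquad
\EE^{Q_k}\Bigl[\int_a^{2a}|u_t-V|^2dt\,\Big|\,{\mathcal F}_a\Bigr].
\]
The mean of the first tends to $0$. The mean of the second is bounded, by
(\ref{drift1}). By Markov's inequality, we can choose a path up to time $a$ for which
$|V|\ge L_k$ and each of the two variables is at most $3/q$ times its mean.

Given this path, the law of $\gamma_{a+\cdot}$ under $Q_k$ is again smooth. Its
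drift, for the initial frame $U_a$, is $u_{a+\cdot}$. The vector $V$ is now
non-random. These conditional laws satisfy (\ref{fast}) with $\ell=T/5$, which
contradicts Proposition~\ref{nofast}. The claim is proved.

For $0\le s<t\le2a$, the Schwarz inequality gives
\[
\int_s^t|u_\theta|d\theta\le(t-s)|V|
+\sqrt2\,(t-s)^{1/4}\Bigl(\int_0^{2a}\sqrt\theta\,|u_\theta-V|^2d\theta\Bigr)^{1/2}.
\]
The last integral is bounded in mean by (\ref{drift2}). Embed $M$ in a Euclidean
space. Under $Q_k$, $\gamma$ is a semimartingale with bounded diffusion coefficient
and with drift bounded by $C(1+|u|)$. Hence its modulus of continuity on $[0,2a]$
tends to zero in probability, uniformly in $k$. Since
$F_k^2\,\PP^{T_k}_{x_k,y_k}\le2Q_k$ on ${\mathcal F}_{t'}$, the lemma follows.
\end{proof}

\begin{pro}\label{compactT}
For $0<T_0<T_1<\infty$ there is $C>0$ such that $\Var(F)\le C\,\EE|DF|^2$ under
$\PP^T_{x,y}$, for all $x,y\in M$, $T\in[T_0,T_1]$ and $F\in\DD$.
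\end{pro}

\begin{proof}
Suppose not. Then there are $(x_k,y_k,T_k)\to(x,y,T)$ and cylindrical functions
$F_k$ with $\EE_kF_k=0$, $\EE_kF_k^2=1$ and $\EE_k|DF_k|^2\to0$. Let $N\ge T_1$.
Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,r_0/2]$ and $\chi=0$ on
$[r_0,\infty)$. Put
\[
G_{k,N}=\chi(\omega_N)F_k,\qquad \Phi_{k,N}=\EE_k[G_{k,N}|{\bf x}].
\]
We have $|DG_{k,N}|\le|DF_k|+C|F_k|1_{\{\omega_N\ge r_0/2\}}$. By Lemma~\ref{tight}
and (\ref{localP}),
\begin{equation}\label{approx}
\limsup_{k\to\infty}\EE_k(F_k-\Phi_{k,N})^2\le\ep_N^2,\qquad
\lim_{N\to\infty}\ep_N=0 .
\end{equation}
For fixed $N$, the densities of ${\bf x}$ converge uniformly to a positive function
as $k\to\infty$. By (\ref{gradient}), the sequence $(\Phi_{k,N})_k$ is bounded in
$W^{1,2}(M^{N-1})$. Hence it is relatively compact in $L^2(M^{N-1})$.

Together with (\ref{approx}), this shows that the $F_k^2$ are uniformly integrable.
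So there is $m$ such that $(F_k\wedge m)\vee(-m)$ has variance at least $1/2$ for
large $k$. We replace $F_k$ by this truncation. Neither $|F_k|$ nor $|DF_k|$
increases, so the estimates above remain valid.

Along a diagonal subsequence, $\Phi_{k,N}\to\Phi_N$ in $L^2(M^{N-1})$ for every $N$.
We regard $\Phi_N$ as a function of the path under $\PP^T_{x,y}$. By (\ref{approx}),
the $L^2$ distance between $\Phi_N$ and $\Phi_{N'}$ is at most $\ep_N+\ep_{N'}$.
Hence $\Phi_N$ converges in $L^2(\PP^T_{x,y})$ to a function $F$ with
$\Var(F)\ge1/2$. Along a subsequence the convergence is almost sure. We show that
$F$ is constant, which is a contradiction. This step is a form of the irreducibility
theorem of \cite{aida98}.

Take $\eta$ from Lemma~\ref{heat}\,(3) with $r=r_0/2$. Let $O_N\subset M^{N-1}$ be
the open set of polygons from $x$ to $y$ whose $N$ steps are all shorter than $\eta$.
By (\ref{gradient}),
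\[
|\nabla\Phi_{k,N}|\le CN\Bigl(\EE_k\bigl[|DF_k|\,\big|\,{\bf x}\bigr]
+m\,\EE_k\bigl[1_{\{\omega_N\ge r_0/2\}}\big|\,{\bf x}\bigr]\Bigr).
\]
As $k\to\infty$, the first term in the bracket tends to $0$ in $L^2$. On compact
subsets of $O_N$, the second term is at most $CNe^{-cN}$ for large $k$. Therefore
$\Phi_N$ has a locally Lipschitz version on $O_N$, with
$|\nabla\Phi_N|\le CN^2e^{-cN}$.

Let $\gamma$ and $\gamma'$ be two continuous paths from $x$ to $y$. Since $M$ is
simply connected, there is a chain $\gamma=\gamma^0,\dots,\gamma^l=\gamma'$ of such
paths in which consecutive members are at uniform distance less than $\eta/4$. For
large $N$, their polygons have steps shorter than $\eta/4$. Moving the vertices along
minimal geodesics, we join the polygons of $\gamma$ and $\gamma'$ by a curve in $O_N$
of length at most $l\eta\sqrt N$. Hence $\Phi_N(\gamma)-\Phi_N(\gamma')\to0$. So $F$
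is almost surely constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $T_0=1/\la_0$. By (\ref{scaling}), we need an inequality with a constant that is
uniform for $T\ge T_0$ and in the end points.

\emph{The simply connected case.} By Proposition~\ref{compactT}, it remains to treat
large $T$. We use Dobrushin's contraction argument \cite{dobrushin}. The heat kernel
converges uniformly to a constant as $t\to\infty$. So there is $S\ge T_0$ such that,
for $t\ge S$, any two probability densities of the form
$z\mapsto{\rm const}\cdot p(t,x',z)p(t,z,x'')$ are at total variation distance at
most $1/4$. Let $C_*$ be the constant of Proposition~\ref{compactT} for $[T_0,4S]$.

For $T>4S$, divide $[0,T]$ into equal steps whose length lies in $[S,2S]$. Let
$\Pi_0$ and $\Pi_1$ be the conditional expectations given the even and the odd
vertices, respectively. Given either family, the pieces are independent bridges with
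durations in $[S,4S]$. By tensorization, in $L^2$,
\begin{equation}\label{blocks}
\|F-\Pi_jF\|^2\le C_*\EE|DF|^2,\qquad j=0,1 .
\end{equation}

For a continuous function $\phi$ of the vertices, let $[\phi]$ be the sum of its
oscillations in the individual variables. Given the even vertices, the odd ones are
independent. Changing one even vertex changes only the laws of its two neighbors,
each by at most $1/4$ in total variation. Hence $[\Pi_0\phi]\le\frac12[\phi]$ when
$\phi$ depends on the odd vertices. The same holds with the parities exchanged.

If $\phi$ has mean zero, then $\|\phi\|\le[\phi]$. So
$\|(\Pi_1\Pi_0)^j\phi\|\le4^{-j}[\phi]$ for such functions of the odd vertices. By
density and the spectral theorem, the self-adjoint operator $\Pi_1\Pi_0\Pi_1$ has
norm at most $1/4$ on functions of mean zero. Thus $\|\Pi_0\Pi_1\|\le1/2$ there. For
$F$ with mean zero we obtain
\[
\|F\|\le\|F-\Pi_0F\|+\|\Pi_0(F-\Pi_1F)\|+\tfrac12\|F\| .
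\]
By (\ref{blocks}), $\Var(F)\le16\,C_*\EE|DF|^2$. This proves the theorem for simply
connected $M$.

\emph{The general case.} By the Cheeger--Gromoll theorem \cite{cg}, the universal
cover of $M$ is isometric to $\RR^j\times M'$. Here $M'$ is compact and simply
connected with $\Ric\ge0$, and it may be a point. Lifting identifies the bridge on
$M$, conditioned on a homotopy class, with a bridge on $\RR^j\times M'$. The latter
is the product of a Euclidean bridge and a bridge on $M'$.

For cylindrical $F$, $|DF|^2$ is the sum of the squared gradients in the two
factors. The Euclidean bridge is Gaussian and satisfies the Poincar\'e inequality
with constant $1$. The bridge on $M'$ satisfies it with a constant that is
independent of the end points and of $T\ge T_0$, by the first case. Tensorization
gives the inequality on each homotopy class, with a common constant. Summing over
the classes gives (\ref{maineq}) for cylindrical $F$. The general case follows by
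density.
\end{proof}

\end{document}
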